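# Isomorphisms of coronas are perturbations at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming $\mathrm{OCA_T}$ and $\mathrm{MA}$, we describe all isomorphisms between coronas of separable C\*-algebras. Each one is the identity map for suitable representations of the two algebras in which their Kadison–Kastler distance vanishes at infinity. For nuclear algebras, each isomorphism agrees with an algebraically trivial one on any given separable subalgebra. Consequently, coronas of separable nuclear C\*-algebras are classified by the germs of the algebras at infinity.

**Contents.** 1. Introduction. 2. General results. 3. Ulam stability in irreducible representations. 4. Spatial isomorphisms. 5. Nuclear C\*-algebras. 6. Applications to corona rigidity. 7. Open problems.

## 1. Introduction

Brown, Douglas and Fillmore asked in [BDF] whether the Calkin algebra has outer automorphisms. It does under the Continuum Hypothesis [PW], and it does not under Todorčević's axiom $\mathrm{OCA_T}$ [Fa]. Since then a central aim of corona rigidity has been to describe, under forcing axioms, all isomorphisms between coronas of separable C\*-algebras (see [FGVV]).

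Throughout, $A$ and $B$ are separable and non-unital. We write $\dot x$ for the image of $x\in\mathcal M(A)$ in the corona $\mathcal Q(A)=\mathcal M(A)/A$, and $A^+$ for the unitization. The following two notions come from [CF] and [Vi].

**Definition 1.1.** An isomorphism $\Phi\colon\mathcal Q(A)\to\mathcal Q(B)$ is *topologically trivial* if the set of pairs of contractions $(x,y)$ with $\Phi(\dot x)=\dot y$ is Borel in the strict topologies. It is *algebraically trivial* if there are positive contractions $a\in1+A$, $b\in1+B$ such that $\Phi$ is induced by an isomorphism $\overline{a\mathcal M(A)a}\to\overline{b\mathcal M(B)b}$ carrying $\overline{aAa}$ onto $\overline{bBb}$.

The earlier results closest to ours are these.

**Theorem 1.2.** *Assume $\mathrm{OCA_T}$ and $\mathrm{MA}$.*

1. *Every isomorphism $\mathcal Q(A)\to\mathcal Q(B)$ is topologically trivial (Vignati [Vi]).*
2. *It is algebraically trivial if $A=B=\mathcal K$ (Farah [Fa]), or if $A$ and $B$ are abelian (Vignati [Vi]).*
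3. *The corona of a direct sum of unital, stably finite, Elliott-classifiable algebras determines all but finitely many summands (Alekseev–Farah–Thom [AFT, §7.2], using [MV2]).*
4. *For $D=C([0,1],\mathcal K)^+$, some automorphism of $\ell_\infty(D)/c_0(D)$ is not algebraically trivial ([AFT, §6.1]; no extra axioms are needed).*

Item (4) is built on Johnson's perturbation example [Jo] and refutes [Vi, Conjecture 5.1]. Its authors conclude that a different notion of triviality is called for. Roydor [Ro] has since proved that a C\*-algebra is Ulam stable with respect to von Neumann algebras if and only if it is nuclear. This extends the argument for (3) to simple nuclear summands, and shows that the same route is closed to non-nuclear algebras.

We identify the missing notion and prove the corresponding rigidity theorem for all separable C\*-algebras. Representations may be degenerate. If $A\subseteq B(H)$, then $\mathcal M(A)$ acts on $\overline{AH}$ and is zero on the complement, and $1_A$ denotes its unit.

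**Definition 1.3.** A sequence in $A$ is *escaping* if it is bounded and converges strictly to $0$. Algebras $A,B\subseteq B(H)$ are *close at infinity* if for every escaping sequence $(x_k)$ in either of them there is an escaping sequence $(y_k)$ in the other with $\|x_k-y_k\|\to0$.

An isomorphism $\Phi\colon\mathcal Q(A)\to\mathcal Q(B)$ is *spatial* if $A$ and $B$ have faithful representations on one Hilbert space such that, for $x\in\mathcal M(A)$ and $y\in\mathcal M(B)$,
$$\Phi(\dot x)=\dot y\iff x-y\in C^*(A\cup B).\tag{1.1}$$

The first two theorems are results of ZFC. They are proved in §4 and §5.

**Theorem A.** *An isomorphism $\mathcal Q(A)\to\mathcal Q(B)$ is topologically trivial if and only if it is spatial. The representations can then be chosen close at infinity. Conversely, (1.1) defines an isomorphism whenever $A$ and $B$ are close at infinity.*

Thus perturbations that decay at infinity, such as the one behind Theorem 1.2(4), account for every Borel isomorphism. For nuclear algebras, no separable subalgebra can detect the failure of Vignati's conjecture.

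**Theorem B.** *Let $A$ and $B$ be nuclear and let $\Phi\colon\mathcal Q(A)\to\mathcal Q(B)$ be a topologically trivial isomorphism. For every separable subalgebra $S\subseteq\mathcal Q(A)$ there is an algebraically trivial isomorphism $\mathcal Q(A)\to\mathcal Q(B)$ that agrees with $\Phi$ on $S$.*

By Theorem 1.2(4), the restriction to $S$ cannot be dropped. Forcing axioms enter only through Theorem 1.2(1), and give the following classification, proved in §6.

**Theorem C.** *Assume $\mathrm{OCA_T}$ and $\mathrm{MA}$. Every isomorphism $\mathcal Q(A)\to\mathcal Q(B)$ is spatial, and one exists if and only if $A$ and $B$ have faithful representations that are close at infinity. If $A$ and $B$ are nuclear, the following are equivalent.*

1. *$\mathcal Q(A)\cong\mathcal Q(B)$.*
2. *There is an algebraically trivial isomorphism $\mathcal Q(A)\to\mathcal Q(B)$.*
3. *There are hereditary subalgebras $A'\subseteq A^+$ and $B'\subseteq B^+$, not contained in $A$ and $B$ respectively, and an isomorphism $A'\to B'$ carrying $A'\cap A$ onto $B'\cap B$.*

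For abelian algebras, (3) says that the points at infinity have homeomorphic pointed neighbourhoods. Some axiom is needed, since Theorem C fails under the Continuum Hypothesis [Gh]. Extending the equivalence of (1) and (2) to all separable algebras would settle the Kadison–Kastler isomorphism problem for unital separable algebras with trivial centre (Corollary 6.1; this link goes back to [Vi, §5]).

The paper has three main steps. In §2, a Baire category argument on the unitary group turns a Borel isomorphism into a single map that is asymptotically multiplicative at infinity. This is a variant of Pettis's argument and of the stabilizer method used in [Fa]. In §3 we prove a form of Ulam stability for such maps that needs no nuclearity, and in §4 we assemble it into Theorem A. In §5 we adapt the intertwining argument of Christensen, Sinclair, Smith, White and Winter [CSSWW] so that it controls infinitely many elements at once. Applications are in §6.

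## 2. General results

We write $D_1$ for the unit ball of $D$, and $x\approx_\delta y$ if $\|x-y\|\le\delta$. The notation $D\subseteq_\gamma E$ means that $\operatorname{dist}(x,E)\le\gamma$ for all $x\in D_1$. The Kadison–Kastler distance $d_{\rm KK}$ is the Hausdorff distance between unit balls.

Fix approximate units $(e_m)$ of $A$ and $(f_m)$ of $B$, consisting of positive contractions with $e_{m+1}e_m=e_m$ and $f_{m+1}f_m=f_m$. For $D=A$, $A^+$ or $\mathcal M(A)$, the *tails* of $D$ are the hereditary subalgebras
$$T_m(D)=\{x\in D: e_mx=xe_m=0\}.$$
Tails for $B$ are defined using $f_m$. A bounded sequence in $A$ is escaping if and only if, up to a norm-null perturbation, its $k$th term lies in $T_{m_k}(A)$ with $m_k\to\infty$.

A property of infinite sets $R\subseteq\mathbb N$ holds *for sparse $R$* if every infinite set has an infinite subset all of whose infinite subsets have the property. This notion is preserved by finite conjunctions.

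Let $(x_k)$ and $(x'_k)$ be escaping. After passing to a subsequence and making a summable perturbation, we have $x_k,x_k'\in\overline{c_kAc_k}$, where $c_k=e_{n_k}-e_{m_k}$ and $m_k<n_k<m_{k+1}$. The $c_k$ are pairwise orthogonal. Hence, for sparse $R$, the series $x_R=\sum_{k\in R}x_k$ converges strictly and
$$\|\dot x_R\|=\limsup_{k\in R}\|x_k\|,\qquad x_Rx'_R-\sum_{k\in R}x_kx_k'\in A.\tag{2.1}$$

For the rest of this section, $\Phi\colon\mathcal Q(A)\to\mathcal Q(B)$ is a topologically trivial isomorphism.

**Definition 2.1.** Escaping sequences $(x_k)$ in $A$ and $(y_k)$ in $B$ are *matched*, written $(x_k)\sim(y_k)$, if $\Phi(\dot x_R)=\dot y_R$ for sparse $R$.

**Lemma 2.2.**

1. *Matching is preserved by sums, products, adjoints, multiplication by a bounded scalar sequence, and norm-null perturbations.*
2. *If $(x_k)\sim(y_k)$, then $\|x_k\|-\|y_k\|\to0$. In particular, each sequence determines the other up to a norm-null sequence.*
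3. *If $(x_k)\sim(y_k)$ and $\Phi(\dot x)=\dot y$, then $(xx_k)\sim(yy_k)$.*

*Proof.* For (1), use (2.1) and pass to subsequences along which the scalars and the perturbations converge summably. For (2), apply (2.1) along any subsequence on which both norms converge. Part (3) is immediate. ∎

**Proposition 2.3.** *There is a map $\varphi\colon A\to B$ such that $(x_k)\sim(\varphi(x_k))$ for every escaping sequence $(x_k)$. It can be chosen so that $\varphi(x^*)=\varphi(x)^*$ and $\|\varphi(x)\|\le\|x\|$.*

*Proof.* The unitary group $U$ of $\mathcal M(A)$ is Polish in the strict topology. The Jankov–von Neumann theorem [Ke, 18.1] gives a Baire measurable map $F\colon U\to\mathcal M(B)_1$ such that $F(u)$ lifts $\Phi(\dot u)$. Let $\Lambda$ be a countable norm-dense subgroup of $U\cap(1+A)$. For $w\in\Lambda$ put
$$\Delta_w(g)=F(wg)-F(g)\in B.$$
Since $B$ is separable and closed norm balls are strictly closed, $\Delta_w$ is Baire measurable for the norm topology of $B$. So there is a dense $G_\delta$ set $G\subseteq U$ on which $F$ is strictly continuous and every $\Delta_w$ is norm continuous [Ke, 8.38]. We may assume $\Lambda G=G$. Fix $g\in G$ and a complete compatible metric $\rho$ on $G$, and let $\beta(u)=\Delta_u(g)F(g)^*$ for $u\in\Lambda$.

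*Claim. If $u_k\in\Lambda$ and $u_k\to1$ strictly, then $(u_k-1)\sim(\beta(u_k))$.*

The sequence $(\beta(u_k))$ is escaping, by continuity of $F$ on $G$. For fixed $w\in\Lambda$, the three numbers
$$\rho(wu_kg,wg),\qquad\|(w-1)(u_k-1)\|,\qquad\|\Delta_w(u_kg)-\Delta_w(g)\|$$
tend to $0$. Inside any infinite set, choose $k_1<k_2<\cdots$ so that all three are less than $2^{-j}$ whenever $k=k_j$ and $w$ is an ordered product of some of $u_{k_1},\dots,u_{k_{j-1}}$.

Let $R=\{r_1<r_2<\cdots\}\subseteq\{k_j\}$, and put $w_0=1$ and $w_j=u_{r_1}\cdots u_{r_j}$. Then $(w_jg)$ is $\rho$-Cauchy, so it converges to some $wg\in G$. Writing $u=u_{r_j}$, we have
$$w_j-w_{j-1}=(u-1)+(w_{j-1}-1)(u-1),$$
$$F(w_jg)-F(w_{j-1}g)=\Delta_u(g)+\big(\Delta_{w_{j-1}}(ug)-\Delta_{w_{j-1}}(g)\big).$$
In both lines the last term is summable in norm. Summing over $j$ gives
$$w-1\in\sum_{k\in R}(u_k-1)+A,\qquad F(wg)-F(g)\in\sum_{k\in R}\Delta_{u_k}(g)+B.$$
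Since $(F(wg)-F(g))F(g)^*$ lifts $\Phi(\dot w-1)$, the claim follows.

Fix a strictly positive $h\in A$. For self-adjoint $x\in A_1$, choose $u(x)\in\Lambda$ within $\|hx\|$ of $\exp(i\arcsin x)$, and put $\varphi(x)=\operatorname{Im}\beta(u(x))$. If $(x_k)$ is an escaping sequence of such elements, then $u(x_k)\to1$ strictly and $\|x_k-\operatorname{Im}u(x_k)\|\to0$. Hence $(x_k)\sim(\varphi(x_k))$.

Extend $\varphi$ to $A$ by taking real and imaginary parts of $x/\max(1,\|x\|)$ and rescaling. Then replace $\varphi(x)$ by $\frac12(\varphi(x)+\varphi(x^*)^*)$, and scale this down if its norm exceeds $\|x\|$. By Lemma 2.2, matching is preserved. ∎

Let $\psi\colon B\to A$ be the corresponding map for $\Phi^{-1}$.

Following [MV1] and [AFT], an *$\varepsilon$-$*$-homomorphism* is a map that sends contractions to contractions and preserves sums, products, adjoints and scalar multiples up to $\varepsilon$, for arguments and scalars of norm at most one.

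**Definition 2.4.** An $\varepsilon$-$*$-homomorphism $\varphi\colon D\to B$ is an *$\varepsilon$-hereditary embedding* if:

- $\varphi(x^*)=\varphi(x)^*$ and $\|\varphi(x)\|\le\|x\|$ for all $x\in D$;
- $\|\varphi(x)\|\ge\|x\|-\varepsilon$ for $x\in D_1$;
- for $x,x'\in D_1$ and $b\in B_1$ there is $z\in D_1$ with $\varphi(x)b\varphi(x')\approx_\varepsilon\varphi(z)$.

**Corollary 2.5.** *For every $\varepsilon>0$ and all large $m$, the restriction to $T_m(A)$ of the map in Proposition 2.3 is an $\varepsilon$-hereditary embedding.*

*Proof.* Counterexamples in arbitrarily remote tails form escaping sequences. Lemma 2.2 rules these out for all conditions except the last.

For the last, take contractions $x_k,x'_k\in T_{m_k}(A)$ with $m_k\to\infty$, and $b_k\in B_1$. The sequence $y_k=\varphi(x_k)b_k\varphi(x_k')$ is escaping. Choose positive contractions $c_k\in T_{m_k}(A)$ with $c_kx_k-x_k\to0$ and $x'_kc_k-x'_k\to0$. The contractions $z_k=c_k\psi(y_k)c_k$ lie in $T_{m_k}(A)$ and are matched with $(\varphi(c_k)y_k\varphi(c_k))$, which is a norm-null perturbation of $(y_k)$. Thus $\varphi(z_k)-y_k\to0$. ∎

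## 3. Ulam stability in irreducible representations

We use three known facts.

**(a) Finite-dimensional stability** [MV1]. An $\varepsilon$-$*$-homomorphism from a finite-dimensional C\*-algebra into any C\*-algebra is close on the unit ball to a $*$-homomorphism. The error depends only on $\varepsilon$ and tends to $0$ with it.

**(b) Transitivity.** Let $\pi$ be an irreducible representation of $D$ on $H_\pi$, and let $F\subseteq H_\pi$ be finite-dimensional. There is a $*$-homomorphism $c\colon C_0(0,1]\otimes B(F)\to D$ with $\pi(c(h\otimes t))|_F=h(1)t$. This follows from Kadison's transitivity theorem and projectivity of cones over matrix algebras [Lo, 10.2.1]. In particular, if $\xi$ is a unit vector, then $\pi(D_1)\xi$ is the unit ball of $H_\pi$.

**(c) Excision** [AAP, Proposition 2.2]. For a pure state $\omega$ there is a net of positive contractions $a_\lambda$ with $\omega(a_\lambda)=1$ and $\|a_\lambda xa_\lambda-\omega(x)a_\lambda^2\|\to0$ for all $x$.

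**Theorem 3.1.** *There is a function $\mu(\varepsilon)\to0$ with the following property for small $\varepsilon$. If $\varphi\colon D\to B$ is an $\varepsilon$-hereditary embedding and $\pi$ is an irreducible representation of $D$, then there are an irreducible representation $\sigma$ of $B$ and an isometry $V\colon H_\pi\to H_\sigma$ such that*
$$\sup_{x\in D_1}\|\sigma(\varphi(x))-V\pi(x)V^*\|\le\mu(\varepsilon).\tag{3.1}$$

*Proof.* Here $\approx$ denotes an error bounded by a universal function of $\varepsilon$ that tends to $0$. Note that $\|\varphi(x)-\varphi(x')\|\le\|x-x'\|+2\varepsilon$ on $D_1$.

*Step 1: the representation $\sigma$.* Fix a unit vector $\xi\in H_\pi$ with vector state $\omega$, and let $(a_\lambda)$ be as in (c). Then $\|xa_\lambda\|\to\|\pi(x)\xi\|$ for $x\in D^+$. Let $q\in B^{**}$ be the weak\* limit of $\varphi(a_\lambda)$ along a cofinal ultrafilter. It is a self-adjoint contraction. For $x,x'\in D_1$, approximate multiplicativity gives
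$$\pi(x)\xi=\pi(x')\xi\ \Rightarrow\ \varphi(x)q\approx\varphi(x')q,\qquad \pi(x)\xi=\xi\ \Rightarrow\ \varphi(x)q\approx q.\tag{3.2}$$
Taking $x=a_\lambda$ and passing to the limit, we get $q^2\approx q$.

In a faithful representation of $B$, choose unit vectors $\zeta_\nu$ with $\|\varphi(a_\nu)\zeta_\nu\|\ge1-2\varepsilon$. Let $\rho\in B^*$ be a weak\* cluster point of the vector functionals of $\varphi(a_\nu)\zeta_\nu$. For fixed $\lambda$ and large $\nu$ we have $\varphi(a_\lambda)\varphi(a_\nu)\approx\varphi(a_\nu)$. Hence $\rho(\varphi(a_\lambda))\approx1$ for every $\lambda$, and so $\rho(q)\approx1$. Therefore $q\approx p$ for a nonzero projection $p\in B^{**}$.

Given $z\in D_1$, use (b) to choose a positive contraction $a\in D$ with $\pi(a)\xi=\xi$ and $\pi(az)\xi=\omega(z)\xi$. By (3.2),
$$q\varphi(z)q\approx q\varphi(az)q\approx q\varphi(\omega(z)a)q\approx\omega(z)q.\tag{3.3}$$
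Now fix a positive contraction $a$ with $\pi(a)\xi=\xi$. For $b\in B_1$, choose $z\in D_1$ with $\varphi(a)b\varphi(a)\approx\varphi(z)$. Then
$$pbp\approx q\varphi(a)b\varphi(a)q\approx\omega(z)p.$$
By Kaplansky's density theorem, every contraction in $pB^{**}p$ is within a small distance of $\mathbb Cp$. So $p$ is a minimal projection.

Let $\sigma$ be the irreducible representation in which $p$ is the projection onto a unit vector $\eta$, and put $W(x)=\sigma(\varphi(x))\eta$. By (3.2) and (3.3), for $x,x'\in D_1$,
$$\|W(x)\|\approx\|\pi(x)\xi\|,\qquad \pi(x)\xi=\pi(x')\xi\ \Rightarrow\ W(x)\approx W(x').\tag{3.4}$$

*Step 2: linearization.* Fix $h_j\in C_0(0,1]$ with $0\le h_j\le1$, $h_j(1)=1$, and $h_jh_l=h_l$ for $j<l$. For finite-dimensional $F\ni\xi$, take $c$ as in (b) and define
$$\vartheta(t)=\lim_{j\to\mathcal U}\sigma\big(\varphi(c(h_j\otimes t))\big),\qquad t\in B(F).$$
The limit is weak, along a free ultrafilter. Computing $\vartheta(s)\vartheta(t)$ as an iterated limit and using $h_jh_l=h_l$ shows that $\vartheta$ is an $\varepsilon$-$*$-homomorphism. By (a), $\vartheta\approx\Theta$ on the unit ball for a $*$-homomorphism $\Theta$.

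Let $t_\zeta\in B(F)$ be the rank one operator $\langle\cdot,\xi\rangle\zeta$. Then $V_F\zeta=\Theta(t_\zeta)\eta$ defines a linear contraction $F\to H_\sigma$. If $x\in D_1$ and $\zeta=\pi(x)\xi\in F$, then $\pi(c(h_j\otimes t_\zeta))\xi=\zeta$ for all $j$, and (3.4) gives $V_F\zeta\approx W(x)$. Taking a weak cluster point as $F$ increases, we obtain a contraction $V\colon H_\pi\to H_\sigma$ with
$$V\pi(x)\xi\approx W(x)\qquad(x\in D_1).$$
By (3.4) and (b), $V^*V\approx1$. So we may replace $V$ by the isometry $V(V^*V)^{-1/2}$.

*Step 3: the estimate.* For $x,x'\in D_1$,
$$V\pi(x)\pi(x')\xi\approx W(xx')\approx\sigma(\varphi(x))V\pi(x')\xi.$$
Hence $V\pi(x)\approx\sigma(\varphi(x))V$.

Every vector in the unit ball of $H_\sigma$ has the form $\sigma(b)\eta$ with $b\in B_1$. With $a$ as in Step 1 and a suitable $z\in D_1$,
$$\sigma(\varphi(x))\sigma(b)\eta\approx\sigma(\varphi(x)b\varphi(a))\eta\approx W(z)\approx V\pi(z)\xi.$$
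Thus $\sigma(\varphi(x))\approx VV^*\sigma(\varphi(x))$. Applying the intertwining estimate to $x^*$ and taking adjoints, we get $VV^*\sigma(\varphi(x))\approx V\pi(x)V^*$. ∎

**Lemma 3.2.** *Let $\delta<1/10$, let $\varphi$ be a $\delta$-hereditary embedding, and let $\pi$ be irreducible. Suppose that $(\sigma,V)$ and $(\sigma',V')$ both satisfy the conclusion of Theorem 3.1 with error $\delta$. Then $\sigma'$ can be unitarily identified with $\sigma$ so that $\|V-V'\|\le8\delta$.*

*Proof.* Take $\xi$, $\omega$ and $a$ as above, and put $\eta=V\xi$ and $\eta'=V'\xi$. If $b\in B_1$ and $\varphi(a)b\varphi(a)\approx_\delta\varphi(z)$ with $z\in D_1$, then both $\langle\sigma(b)\eta,\eta\rangle$ and $\langle\sigma'(b)\eta',\eta'\rangle$ are within $4\delta$ of $\omega(z)$. These two pure states are therefore at distance at most $8\delta<2$, so we may identify $\sigma'$ with $\sigma$.

Their distance equals $2(1-|\langle\eta,\eta'\rangle|^2)^{1/2}$. After adjusting the identification by a phase, $\|\eta-\eta'\|\le6\delta$. For $x\in D_1$ we then have
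$$V\pi(x)\xi\approx_\delta\sigma(\varphi(x))\eta\approx_{6\delta}\sigma(\varphi(x))\eta'\approx_\delta V'\pi(x)\xi.\qquad∎$$

## 4. Spatial isomorphisms

We will repeatedly use the row–column inequality
$$\Big\|\sum p_jt_jq_j\Big\|\le\Big\|\sum p_jp_j^*\Big\|^{1/2}\,\sup_j\|t_j\|\,\Big\|\sum q_j^*q_j\Big\|^{1/2}.\tag{4.1}$$

**Proposition 4.1.** *Let $A,B\subseteq B(H)$ be close at infinity, and put $C=C^*(A\cup B)$.*

1. *For $c\in C$, both $\|c(1_A-e_n)\|$ and $\|c(1_B-f_n)\|$ tend to $0$. Moreover $1_A-1_B\in C$.*
2. *$\mathcal N=\mathcal M(A)+C=\mathcal M(B)+C$ is a C\*-algebra containing $C$ as an ideal, with $\mathcal M(A)\cap C=A$ and $\mathcal M(B)\cap C=B$.*

*In particular, (1.1) defines an isomorphism $\mathcal Q(A)\cong\mathcal N/C\cong\mathcal Q(B)$.*

*Proof.* The operator $1_A-e_n$ is the strong limit of $e_l-e_n$ as $l\to\infty$. Therefore, for $t\in B(H)$,
$$\|tx_k\|\to0\text{ for every escaping }(x_k)\text{ in }A\quad\Longrightarrow\quad\|t(1_A-e_n)\|\to0.\tag{4.2}$$
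By closeness at infinity, this applies to $t\in A\cup B$, hence to $t\in C$, and also to $t=1-1_B$.

It follows that $xc=\lim xe_nc\in C$ for $x\in\mathcal M(A)$ and $c\in C$, and that $\mathcal M(A)\cap C=A$. The same statements hold for $B$. Next, $(1-1_B)1_A=\lim(1-1_B)e_n\in C$, and symmetrically $1_B(1-1_A)\in C$. Subtracting gives $1_A-1_B\in C$.

It remains, by symmetry, to show that each $x\in\mathcal M(A)$ lies in $\mathcal M(B)+C$. Choose a rapidly increasing sequence $(n_j)$, and let $b_0=f_{n_1}$ and $b_j=f_{n_{j+1}}-f_{n_j}$ for $j\ge1$. By (1), we can arrange that $\|b_jxf_{n_{j-1}}\|$ and $\|b_jx(1_B-f_{n_{j+2}})\|$ are summable. Modulo $C$ we then have
$$x\equiv1_Bx1_B\equiv\sum_{r=-1}^1\sum_{j\ge1}b_jxb_{j+r}.$$

Fix $r$. The sequence $(b_j^{1/2})$ is escaping in $B$, so it is asymptotic to an escaping sequence $(a_j)$ in $A$. In turn, $(a_jxa_{j+r})$ is asymptotic to an escaping sequence $(y_j)$ in $B$. Hence $\|b_j^{1/2}xb_{j+r}^{1/2}-y_j\|\to0$. By (4.1), the series $\sum_jb_j^{1/2}y_jb_{j+r}^{1/2}$ converges strictly in $\mathcal M(B)$, and it differs from $\sum_jb_jxb_{j+r}$ by a norm-convergent series in $C$. ∎

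**Proposition 4.2.** *If $\Phi$ is a topologically trivial isomorphism, then $A$ and $B$ have faithful representations on one Hilbert space in which $(x_k)\sim(y_k)$ implies $\|x_k-y_k\|\to0$.*

*Proof.* Let $\delta_j=2^{-j-10}$, and choose $\varepsilon_j\le\delta_j$ small enough for Theorem 3.1, with $\mu(\varepsilon_j)\le\delta_j$. Choose $m_1<m_2<\cdots$ so that $\varphi$ is an $\varepsilon_j$-hereditary embedding on $D_j=T_{m_j}(A)$.

Fix an irreducible representation $\pi$ of $A$. We construct a representation $\sigma$ of $B$ and an isometry $V\colon H_\pi\to H_\sigma$ such that
$$\|\sigma(\varphi(x))-V\pi(x)V^*\|\le200\delta_j\qquad(x\in(D_j)_1,\ j\ge1).\tag{4.3}$$
Let $H_j=\overline{\pi(D_j)H_\pi}$. If $H_1=0$, take $\sigma=0$ and $V=1$.

Otherwise, $D_j$ acts irreducibly on each nonzero $H_j$, and Theorem 3.1 provides pairs $(\sigma_j,V_j)$. Apply Lemma 3.2 on $D_{j+1}$, successively in $j$. We may then assume that all $\sigma_j$ equal one representation $\sigma$, and that $\|V_{j+1}-V_j|_{H_{j+1}}\|\le8\delta_j$.

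If two isometries $X,Y$ are at a small distance $\delta$, then $YX^*+(1-YY^*)(1-XX^*)$ is within $3\delta$ of $1$. Its unitary part $u$ satisfies $uX=Y$ and $\|u-1\|\le6\delta$. So there are unitaries $u_j$ with
$$u_jV_j|_{H_{j+1}}=V_{j+1},\qquad\|u_j-1\|\le48\delta_j.$$
Let $V$ be the norm limit of $u_j\cdots u_1V_1$, stopping at the last nonzero $H_j$ if there is one. This is an isometry on $H_1$ with $\|V|_{H_j}-V_j\|\le96\delta_j$. Hence (4.3) holds whenever $H_j\ne0$.

If $H_j=0$, let $r=\sup_{x\in(D_j)_1}\|\sigma(\varphi(x))\|$. The estimate at the last nonzero level gives $r\le1/2$. Every contraction in $D_j$ is a product of two contractions, so $r\le r^2+\varepsilon_j$ and therefore $r\le2\delta_j$. Thus (4.3) holds in this case too. Finally, extend $V$ to $H_\pi$ by adding the summand $H_\pi\ominus H_1$ to $H_\sigma$, with $B$ acting on it as zero.

Take the direct sum of the pairs $(V\pi(\cdot)V^*,\sigma)$ over a faithful family of irreducible $\pi$. This gives a faithful representation of $A$ and a representation $\sigma$ of $B$. By (4.3) and Lemma 2.2, $\|x_k-\sigma(y_k)\|\to0$ for all matched pairs.

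Every escaping sequence $(y_k)$ in $B$ is matched with $(\psi(y_k))$, so $\|\sigma(y_k)\|-\|y_k\|\to0$. Hence $\ker\sigma\cap T_n(B)=0$ for some $n$, and $\sigma$ is faithful on the ideal $J$ generated by $T_n(B)$. Add a faithful representation of $B/J$, with $A$ acting as zero. This makes $\sigma$ faithful. The conclusion is preserved because escaping sequences tend to $0$ in norm in $B/J$. ∎

*Proof of Theorem A.* The last assertion is Proposition 4.1.

Suppose that $\Phi$ is spatial, and let $(c_i)$ be dense in $C^*(A\cup B)$. On pairs of contractions, the graph of $\Phi$ is
$$\bigcap_n\bigcup_i\{(x,y):\|x-y-c_i\|\le1/n\}.$$
The sets in braces are strictly closed, so $\Phi$ is topologically trivial.

Suppose that $\Phi$ is topologically trivial, and use the representations of Proposition 4.2. The maps $\varphi$ and $\psi$ show that $A$ and $B$ are close at infinity. Let $\Phi(\dot x)=\dot y$, and let $(x_k)$ be escaping in $A$. By Lemma 2.2(3),
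$$\|xx_k-y\varphi(x_k)\|\to0,\qquad\|x_k-\varphi(x_k)\|\to0.$$
So $\|(x-y)x_k\|\to0$, and (4.2) gives $(x-y)1_A=\lim(x-y)e_n\in C$. Since $1_A$ represents the unit of $\mathcal N/C$, we get $x-y\in C$. Hence $\Phi$ is the isomorphism of Proposition 4.1. ∎

## 5. Nuclear C\*-algebras

We use the following results about a separable nuclear algebra $D$ and another algebra $E$ on the same Hilbert space.

**(d) Amplification** ([Ch, Theorem 3.1]; see [CSSWW, §2]). For every $\delta>0$ there is a universal $\gamma>0$ such that $D\subseteq_\gamma E$ implies $D\otimes\mathcal K\subseteq_\delta E\otimes\mathcal K$.

**(e) Isomorphism** [CSSWW, Theorem 4.3]. For every $\delta>0$ there is a universal $\gamma>0$ with the following property. If $d_{\rm KK}(D,E)<\gamma$ and $X\subseteq D_1$ is finite, then there is an isomorphism $\theta\colon D\to E$ with $\theta(x)\approx_\delta x$ for $x\in X$.

**(f) Approximate diagonals** ([Ha]; see [CSSWW, §3]). Given a finite $X\subseteq D$ and $\varepsilon>0$, there is a convex combination $t=\sum_i\lambda_ia_i^*\otimes a_i$ with $a_i\in D_1$ such that, for $x\in X$,
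$$\|xt-tx\|_{D\widehat\otimes D}<\varepsilon,\qquad\Big\|\sum_i\lambda_ia_i^*a_ix-x\Big\|<\varepsilon.$$

In this section $A,B\subseteq B(H)$ are nuclear and close at infinity, and $C$, $\mathcal N$ and $\Phi$ are as in Proposition 4.1. The algebra $C^+=C+\mathbb C1_A$ contains $A^+=A+\mathbb C1_A$ and $B^+=B+\mathbb C1_B$. Let $\chi$ be its character with kernel $C$. We also write $\chi$ for $\chi\otimes\mathrm{id}\colon C^+\otimes\mathcal K\to\mathcal K$ and for its extension to multipliers.

Let $p_0\in\mathcal K$ be the projection onto the basis vector with index $0$. We identify an operator $x$ on $H$ with $x\otimes p_0$.

### 5.1. Close corners

A tail of $A$ need not be close to a hereditary subalgebra of $B$ in any evident way. We get around this by realizing a tail as a corner of the stabilization, since projections can be perturbed.

**Lemma 5.1.** *For every $\gamma>0$ there are $m$ and projections $P\in\mathcal M(A^+\otimes\mathcal K)$ and $Q\in\mathcal M(B^+\otimes\mathcal K)$ with $\chi(P)=\chi(Q)=p_0$ such that $P$ acts as the identity on $T_m(\mathcal M(A))$, and*
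$$D=P(A^+\otimes\mathcal K)P,\qquad E=Q(B^+\otimes\mathcal K)Q$$
*satisfy $d_{\rm KK}(D,E)<\gamma$.*

*Proof.* Given $\delta>0$, closeness at infinity gives $T_l(A)\subseteq_\delta B$ for large $l$. We claim that then $T_l(A^+)\subseteq_{2\delta}B^+$.

Let $x\in T_l(A^+)$ be a contraction. For $k>l$ we have $xe_k\in T_l(A)$. Letting $k\to\infty$ gives $\|x(1-1_B)\|\le\delta$, and also $\operatorname{dist}(xf_n,B)\le\delta$ for every $n$. Since $x-\chi(x)1_B\in C$, we have
$$x(1_B-f_n)-\chi(x)(1_B-f_n)\to0.$$
The decomposition $x=x(1-1_B)+xf_n+x(1_B-f_n)$ proves the claim.

Tails are nuclear. By the claim, (d) and symmetry, for any small $\delta$ we can choose $n$ and then $l$ so that
$$T_n(B^+)\otimes\mathcal K\subseteq_\delta A^+\otimes\mathcal K,\qquad T_l(A^+)\otimes\mathcal K\subseteq_\delta B^+\otimes\mathcal K,\qquad\|f_{n+1}(1_A-e_l)\|<\delta.$$

Choose nonnegative $h_i\in C_0(0,1]$, for $i\ge0$, with $\sum h_i^2=1$ on $(0,1]$, $h_0(1)=1$, and $h_ih_j=0$ for $|i-j|\ge2$. Put $g=1_A-e_{l+1}$ and
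$$P=\big(h_i(g)h_j(g)\big)_{i,j\ge0}.$$
This is a tridiagonal projection with entries in $T_l(A^+)$ and $\chi(P)=p_0$. It acts as the identity on $T_m(\mathcal M(A))$ for $m=l+1$.

Approximate its entries within $O(\delta)$ by elements of $B^+$ with the same values under $\chi$. This gives a self-adjoint tridiagonal matrix within $O(\delta)$ of $P$. Its spectral projection $Q$ for $[1/2,\infty)$ is a multiplier of $B^+\otimes\mathcal K$, with $\chi(Q)=p_0$ and $\|P-Q\|=O(\delta)$.

A contraction in $D$ lies in $T_l(A^+)\otimes\mathcal K$. Approximating it in $B^+\otimes\mathcal K$ and compressing by $Q$ shows that it is within $O(\delta)$ of $E$.

Conversely, $\|(f_{n+1}\otimes1)P\|<\delta$, so $\|(f_{n+1}\otimes1)Q\|=O(\delta)$. A contraction in $E$ is therefore within $O(\delta)$ of a contraction in $T_n(B^+)\otimes\mathcal K$. Approximating this in $A^+\otimes\mathcal K$ and compressing by $P$ finishes the proof. ∎

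Suppose that $\theta\colon D\to E$ is an isomorphism with $\chi\circ\theta=\chi$. Then it maps $P(A\otimes\mathcal K)P$ onto $Q(B\otimes\mathcal K)Q$. It therefore extends to an isomorphism
$$\theta\colon P\mathcal M(A\otimes\mathcal K)P\to Q\mathcal M(B\otimes\mathcal K)Q$$
that is strictly continuous on bounded sets.

**Lemma 5.2.** *For such $\theta$, the formula*
$$\Psi(\dot x)=\theta(x)_{00}+B\qquad(x\in T_{m+1}(\mathcal M(A)))$$
*defines an isomorphism $\mathcal Q(A)\to\mathcal Q(B)$. For every unitary $u\in\mathcal Q(B)$, the isomorphism $\operatorname{Ad}u\circ\Psi$ is algebraically trivial, and it is induced by a map $\alpha$ as in Definition 1.1 with $\alpha(a)=b$.*

*Proof.* Lift $u$ to a contraction $t\in\mathcal M(B)$. Put $g=1_A-e_{m+1}\in D$ and $v=\theta(g)t^*$.

Since $t^*t\in1+B$, we have $vv^*\in\theta(gDg)$. So $vv^*=\theta(a^2)$ for a positive contraction $a\in T_m(A^+)$ with $\chi(a)=1$. Also $v^*v=b^2$ for a positive contraction $b\in1+B$.

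Let $w$ be the partial isometry in the polar decomposition of $v$. Conjugation by $w^*$ is an isomorphism between the hereditary subalgebras of $\mathcal M(B\otimes\mathcal K)$ generated by $vv^*$ and $v^*v$, and it respects the ideal $B\otimes\mathcal K$. Thus $\alpha(x)=w^*\theta(x)w$ is an isomorphism $\overline{a\mathcal M(A)a}\to\overline{b\mathcal M(B)b}$. It carries $\overline{aAa}$ onto $\overline{bBb}$, and $\alpha(a)=b$. For $x\in T_{m+1}(\mathcal M(A))$,
$$\alpha(axa)=v^*\theta(x)v=t\,\theta(x)_{00}\,t^*.$$
This proves both assertions. ∎

The map $\alpha$ is also strictly continuous on bounded sets, as one sees from the identity $\alpha(x)y=\alpha(x(1-a))y+\alpha(x)by$ for $y\in B$.

### 5.2. Control at infinity

The next lemma is a version of an averaging result in [CSSWW, §3]. Write $\widetilde D$ and $\widetilde E$ for the algebras with the identity operator adjoined.

**Lemma 5.3.** *Let $\kappa=1/400$. For every finite $X\subseteq D_1$ and $\varepsilon>0$ there is a finite $X'\subseteq D_1$ with the following property. If $*$-homomorphisms $\theta,\theta'\colon D\to E$ are within $\kappa$ of each other on $X'$, then some unitary $u\in\widetilde E$ satisfies $\|u-1\|\le5\kappa$ and $u\theta'(x)u^*\approx_\varepsilon\theta(x)$ for $x\in X$.*

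*Proof.* Apply (f) to $\widetilde D$ and $X\cup X^*\cup\{1\}$, with a small tolerance $\varepsilon'$. Write $a_i=\mu_i1+2a_i'$ with $a_i'\in D_1$, and let $X'=\{a_i'\}$. The element $s=\sum_i\lambda_i\theta(a_i)^*\theta'(a_i)$ satisfies
$$\|s-1\|\le2\kappa+\varepsilon',\qquad\theta(x)s\approx_{\varepsilon'}s\theta'(x)\quad(x\in X\cup X^*).$$
So $s^*s$ commutes with $\theta'(X)$ up to $2\varepsilon'$. For small $\varepsilon'$, the unitary $u=s(s^*s)^{-1/2}$ is as required. ∎

Fix $\gamma\le\kappa$ small enough for (e) with $\delta=\kappa/2$, and fix $m,D,E$ as in Lemma 5.1.

**Proposition 5.4.** *Let $Y_k$ be finite sets of contractions in $T_{m_k}(A)$, where $m\le m_k\to\infty$. There is an isomorphism $\theta\colon D\to E$ with $\chi\circ\theta=\chi$ and*
$$\limsup_k\max_{y\in Y_k}\|\theta(y)-y\|\le1/15.$$

*Proof.* Every element of $E$ differs from a scalar multiple of $1_B$ by an element of $B\otimes\mathcal K$. By Proposition 4.1(1), each fixed $U\in\widetilde E$ therefore satisfies
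$$\max_{y\in Y_k}\|[U,y]\|\to0.\tag{5.1}$$

Let $(y_j)$ be dense in $E_1$. We construct isomorphisms $\theta_n\colon D\to E$ and unitaries $u_n\in\widetilde E$, writing $U_n=u_1\cdots u_n$ and $U_0=U_{-1}=1$. At the start of stage $n$, the unitary $U_{n-2}$ is known. We make the following choices in order.

1. By (5.1), choose $k_n>k_{n-1}$ so that $\|[U_{n-2},y]\|\le2^{-n}$ for $y\in Y_k$ and $k>k_n$.
2. Choose a finite $X_n\subseteq D_1$ containing $X_{n-1}$, the sets $Y_k$ for $k\le k_n$, and the first $n$ terms of a fixed dense sequence in $D_1$. For each $j\le n$, also include an element within $\gamma$ of $U_{n-2}^*y_jU_{n-2}$.
3. Choose $X_n'\supseteq X_n\cup X_{n-1}'$ as in Lemma 5.3 for $X_n$ and $2^{-n}$.
4. By (e), choose $\theta_n$ within $\kappa/2$ of the inclusion on $X_n'$.
5. If $n\ge2$, choose $u_{n-1}$ with $\|u_{n-1}-1\|\le5\kappa$ such that $\operatorname{Ad}u_{n-1}\circ\theta_n$ is within $2^{-(n-1)}$ of $\theta_{n-1}$ on $X_{n-1}$.

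The isomorphisms $\alpha_n=\operatorname{Ad}U_{n-1}\circ\theta_n$ converge pointwise to an injective $*$-homomorphism $\theta$, which is within $2^{1-n}$ of $\alpha_n$ on $X_n$.

If $x$ is the element chosen for $y_j$ in step 2, then $\|\alpha_n(x)-y_j\|\le\kappa/2+10\kappa+\gamma\le12\kappa$. Hence $E\subseteq_{1/2}\theta(D)$, and $\theta$ is onto by Riesz's lemma.

Next, $\chi\circ\theta$ is the pointwise limit of $\chi\circ\theta_n$, so $\|\chi\circ\theta-\chi\|\le\kappa/2$. Distinct characters are at distance at least one, so $\chi\circ\theta=\chi$.

Finally, let $y\in Y_k$ with $k_n<k\le k_{n+1}$. Then $y\in X_{n+1}$, and
$$\theta(y)\approx_{2^{-n}}\operatorname{Ad}(U_{n-2}u_{n-1}u_n)(\theta_{n+1}(y))\approx_{21\kappa}\operatorname{Ad}U_{n-2}(y)\approx_{2^{-n}}y.$$
Since $21\kappa<1/15$, this completes the proof. ∎

A second averaging turns this fixed small error into exact agreement in the corona.

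*Proof of Theorem B.* By Theorem A we may use the setting of this section. Choose self-adjoint contractions $s_j\in T_{m+1}(\mathcal M(A))$ whose images generate a C\*-algebra containing $S$.

Using quasicentral approximate units [Ar], choose $m<l_0<l_1<\cdots$ and convex combinations $c_n$ of $\{e_l:l_n<l\le l_{n+1}\}$ such that, for $n\ge1$, the elements $d_n=(c_{n+1}-c_n)^{1/2}$ satisfy
$$\|[d_n,s_j]\|\le2^{-n}\quad(j\le n),\qquad\text{and}\qquad T_{l_{n-1}}(A)\subseteq_{2^{-n}}B.$$
Then $\sum_{n\ge N}d_n^2=1_A-c_N$, and $d_nd_l=0$ for $|n-l|\ge2$. The element $r_n=c_{n+2}-c_{n-1}$ lies in $T_{l_{n-1}}(A)$ and satisfies $r_nd_n=d_n$.

Apply (f) to $T_{l_{n-1}}(A)$ and the set $\{d_n,r_ns_1r_n,\dots,r_ns_nr_n\}$, with tolerance $2^{-n}$. This gives $t_n=\sum_i\lambda_{ni}a_{ni}^*\otimes a_{ni}$. Let $\theta$ be given by Proposition 5.4 for $Y_n=\{d_n\}\cup\{a_{ni}\}_i$, and let $\Psi$ be as in Lemma 5.2. Put
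$$z_n=\sum_i\lambda_{ni}a_{ni}^*\theta(a_{ni}),\qquad Z_n=d_nz_n\theta(d_n),\qquad Z=\sum_{n\ge1}Z_n.$$
The last series converges strongly, by (4.1).

*Claim 1. $Z\in\mathcal N\otimes\mathcal K$.*

Each $Z_n$ lies in $C\otimes\mathcal K$. Approximating the contractions $d_na_{ni}^*$ in $B$ gives $Z_n'\in B\otimes\mathcal K$ with $\sum\|Z_n-Z_n'\|<\infty$.

For $y\in B\otimes\mathcal K$, both $y(1_A-c_N)y^*$ and $y^*\theta(1_A-c_N)y$ tend to $0$ in norm. The first does so by Proposition 4.1(1), and the second by strict continuity of $\theta$. By (4.1), the series $\sum yZ_n$ and $\sum Z_ny$ converge in norm. Hence $\sum Z'_n$ converges strictly in $\mathcal M(B\otimes\mathcal K)$, and all matrix entries of $Z$ lie in $\mathcal N$.

With $g=1_A-e_{m+1}$ we have $Z=gZ\theta(g)$, and $g,\theta(g)\in\mathcal N\otimes\mathcal K$. This proves the claim.

Pass to the quotient $(\mathcal N\otimes\mathcal K)/(C\otimes\mathcal K)=\mathcal Q(B)\otimes\mathcal K$. Both $g$ and $\theta(g)$ map to $1\otimes p_0$, so $Z$ maps to $\zeta\otimes p_0$ for some $\zeta\in\mathcal Q(B)$. Likewise, $s_j$ maps to $\Phi(\dot s_j)\otimes p_0$, and $\theta(s_j)=\theta(g)\theta(s_j)\theta(g)$ maps to $\Psi(\dot s_j)\otimes p_0$.

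*Claim 2. $\Phi(\dot s_j)\zeta=\zeta\Psi(\dot s_j)$ for all $j$.*

Let $s=s_j$ and $n\ge j$. In the projective tensor norm,
$$sd_nt_nd_n\approx_{2^{-n}}d_n(r_nsr_n)t_nd_n\approx_{2^{-n}}d_nt_n(r_nsr_n)d_n\approx_{2^{-n}}d_nt_nd_ns.$$
Applying the contraction $x\otimes y\mapsto x\theta(y)$ gives $\|sZ_n-Z_n\theta(s)\|\le3\cdot2^{-n}$. Therefore $sZ-Z\theta(s)\in C\otimes\mathcal K$.

*Claim 3. $\zeta$ is invertible.*

Let $\delta=1/15$ and $q_n=\sum_i\lambda_{ni}a_{ni}^*a_{ni}$. The element $z_n$ is within $\delta+o(1)$ of both $q_n$ and $\theta(q_n)$, and $q_nd_n\approx_{2^{-n}}d_n$. So each of
$$\|d_nz_n-d_n\|,\qquad\|z_n\theta(d_n)-\theta(d_n)\|,\qquad\|d_n-\theta(d_n)\|$$
is at most $\delta+o(1)$. Now
$$Z^*Z-\theta((1_A-c_1)^2)=\sum_{|n-l|\le1}\theta(d_n)\big[z_n^*d_nd_lz_l-\theta(d_nd_l)\big]\theta(d_l),$$
$$ZZ^*-(1_A-c_1)^2=\sum_{|n-l|\le1}d_n\big[z_n\theta(d_nd_l)z_l^*-d_nd_l\big]d_l.$$
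Every bracket has norm at most $4\delta+o(1)$, and every summand lies in $C\otimes\mathcal K$. Apply (4.1) to each of the three diagonals, after discarding finitely many terms. We obtain
$$\|\zeta^*\zeta-1\|\le12\delta<1,\qquad\|\zeta\zeta^*-1\|\le12\delta<1.$$
This proves the claim.

By Claim 2 and its adjoint, $\zeta^*\zeta$ commutes with each $\Psi(\dot s_j)$. The unitary $u=\zeta|\zeta|^{-1}$ therefore satisfies $\Phi=\operatorname{Ad}u\circ\Psi$ on $S$. By Lemma 5.2, $\operatorname{Ad}u\circ\Psi$ is algebraically trivial. ∎

## 6. Applications to corona rigidity

*Proof of Theorem C.* The first assertion follows from Theorem 1.2(1) and Theorem A. Now let $A$ and $B$ be nuclear.

Assume (1). Theorem 1.2(1) and Theorem B give (2). By Lemma 5.2, the resulting map $\alpha$ satisfies $\alpha(a)=b$. It therefore carries $\overline{aA^+a}=\overline{aAa}+\mathbb Ca$ onto $\overline{bB^+b}$, which gives (3). Clearly (2) implies (1).

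Assume (3), and call the isomorphism $\alpha$. Choose a positive contraction $a\in A'\cap(1+A)$. Then $b=\alpha(a)\in1+B$, and $\alpha$ restricts to an isomorphism from $A_a=\overline{aAa}$ onto $B_b=\overline{bBb}$. Its extension to multiplier algebras takes $a$ to $b$.

Inside $A^{**}$ we have $\overline{a\mathcal M(A)a}=\overline{a\mathcal M(A_a)a}$. Indeed, the left side multiplies $A_a$. Conversely, $aA\subseteq\overline{A_aA}$ shows that $aza\in\mathcal M(A)$ for every $z\in\mathcal M(A_a)$. The same equality holds for $b$. So the extension maps $\overline{a\mathcal M(A)a}$ onto $\overline{b\mathcal M(B)b}$, which gives (2). ∎

For reduced products, Theorem A shows that the corona retains exactly the Kadison–Kastler distance. No approximation property is needed.

**Corollary 6.1.** *Assume $\mathrm{OCA_T}$ and $\mathrm{MA}$. Let $A_n$ and $B_n$ be nonzero, separable and unital, with no nontrivial central projections. The following are equivalent.*

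1. *$\prod A_n/\bigoplus A_n\cong\prod B_n/\bigoplus B_n$.*
2. *There are a bijection $\pi$ between cofinite subsets of $\mathbb N$ and faithful representations of $A_{\pi(n)}$ and $B_n$ on common Hilbert spaces such that $d_{\rm KK}(A_{\pi(n)},B_n)\to0$.*

*Proof.* Put $A=\bigoplus A_n$ and $B=\bigoplus B_n$. If (2) holds, the direct sum of the representations makes $A$ and $B$ close at infinity, so (1) holds by Proposition 4.1.

Assume (1). By Theorem C we may represent $A$ and $B$ so that they are close at infinity. Let $p_n$ and $q_n$ be the units of $A_n$ and $B_n$. There are escaping sequences of projections $p_n'\in B$ and $q_n'\in A$ with $\|p_n-p_n'\|\to0$ and $\|q_n-q_n'\|\to0$.

For any contractions $y_n\in B$, the sequence $p_n'y_n(1-p_n')$ is escaping, because $B$ has a central approximate unit. It is asymptotic to a sequence $(x_n)$ in $A$, and hence to $p_nx_n(1-p_n)=0$. Thus
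$$\sup_{y\in B_1}\|p'_ny(1-p_n')\|\to0.$$
By Kadison transitivity, $p'_n$ is central for large $n$. It is then a nonzero finite sum of projections $q_j$, with indices tending to infinity. The same holds for $q_j'$.

If $q_j\le p'_n$ and $n$ is large, then $q'_jp_n$ is close to $q_j'$. These projections commute, so $q_j'=p_n$, and consequently $q_j=p_n'$. By symmetry, this defines a bijection $\pi$ between cofinite sets with $\|p_{\pi(j)}-q_j\|\to0$.

Any sequence of contractions $x_j\in A_{\pi(j)}$ is asymptotic to a sequence $(y_j)$ in $B$, and hence to $q_jy_jq_j\in B_j$. The symmetric statement also holds, so $d_{\rm KK}(A_{\pi(j)},B_j)\to0$. ∎

If the $A_n$ are nuclear, (e) turns condition (2) into $A_{\pi(n)}\cong B_n$ for all but finitely many $n$. This contains Theorem 1.2(3), as well as its extension by way of [Ro].

Theorem C also applies to coronas that are far from being reduced products. The case $D=E=\mathbb C$ of the next result is due to Vignati [Vi].

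**Corollary 6.2.** *Assume $\mathrm{OCA_T}$ and $\mathrm{MA}$. Let $X$ and $Y$ be second countable, locally compact, non-compact Hausdorff spaces. Let $D$ and $E$ be unital, simple, separable and nuclear. Then $\mathcal Q(C_0(X,D))\cong\mathcal Q(C_0(Y,E))$ if and only if $D\cong E$ and the points at infinity of the one-point compactifications of $X$ and $Y$ have homeomorphic pointed neighbourhoods.*

*Proof.* We use condition (3) of Theorem C. The stated conditions clearly imply it.

Conversely, the primitive ideal space of $C_0(X,D)^+$ is the one-point compactification of $X$. The primitive ideal space of a hereditary subalgebra $A'$ as in (3) is an open neighbourhood of infinity. Since $A'$ contains a function equal to $1$ at infinity, its fibres at all sufficiently remote points of $X$ equal $D$. The same is true for $B'$. An isomorphism as in (3) therefore gives a pointed homeomorphism, together with isomorphisms $D\cong E$ of the remote fibres. ∎

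## 7. Open problems

**Question 7.1.** Which non-nuclear C\*-algebras satisfy the conclusion of Theorem B?

**Question 7.2.** Which separable nuclear C\*-algebras have the property that every spatial automorphism of the corona is algebraically trivial?

**Question 7.3.** Is there an analogue of Theorem A for Borel $*$-homomorphisms between coronas? Surjectivity was used above to obtain the last condition of Definition 2.4.
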